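\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\slope}{\operatorname{slope}}

\title{K-stability of Fano weighted complete intersections\\ near the Lichnerowicz bound}
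\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a numerical criterion for every quasi-smooth member of a family of Fano weighted complete intersections to be K-stable, in arbitrary dimension and codimension. The criterion compares the order of vanishing of the equations with the Lichnerowicz defects of the largest and the smallest weight. For hypersurfaces it is optimal up to an absolute constant. In particular, the Lichnerowicz bound is asymptotically the only obstruction to Sasaki--Einstein metrics on the links, as the order of the equations grows. To prove it, we extend an optimal degeneration to the ambient space, where the partial derivatives become locally nilpotent derivations, and we estimate their effect on valuations by convex geometry.
\end{abstract}

\section{Introduction}

A Fano variety admits a K\"ahler--Einstein metric exactly when it is K-polystable, but this condition is hard to check even for varieties given by explicit equations. It is expected that every smooth Fano complete intersection, other than a linear space or a quadric, is K-stable. This is known for general members \cite{CDG}. For all smooth members it is known for hypersurfaces of index one \cite{Fuj} and two \cite{AZ1}, and of index $r$ and dimension at least $r^3$ \cite{AZ2}. It is also known for cubics, quartics, and hypersurfaces of degree $d$ and dimension at most $2d$; see \cite{LX} and the references there. In higher codimension $c$, Zhuang \cite{Zhu} treated index one in dimension at least $10c$, and Hu \cite{Hu} treated hypersurfaces of index one in quadrics.

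The weighted version of the problem asks which links of weighted homogeneous singularities carry Sasaki--Einstein metrics. Give the variables of $P=\C[x_1,\dots,x_N]$ positive integer weights $a_i$ with greatest common divisor one. Let $f_1,\dots,f_c$ be a regular sequence of homogeneous polynomials of degrees $d_j$, and put
\[
R=P/(f_1,\dots,f_c),\qquad X=\Proj R,\qquad n=\dim X\geq1,\qquad I=\sum a_i-\sum d_j .
\]
We assume $I>0$. We equip $X$ with its orbifold boundary $\Delta$, which is zero in the well-formed case, and K-stability always refers to the pair. Gauntlett, Martelli, Sparks and Yau \cite{GMSY} found the \emph{Lichnerowicz obstruction}: if $X$ is quasi-smooth and K\"ahler--Einstein, then $I\leq(n+1)a_{\min}$. We measure the distance to this bound by the \emph{defects}
\[
\eta_{\min}=1-\frac{I}{(n+1)a_{\min}},\qquad \eta_{\max}=1-\frac{I}{(n+1)a_{\max}} .
\]

For Brieskorn--Pham polynomials the strict Lichnerowicz bound is sufficient \cite{LST}; the proof uses the special form of the equation. Results that apply to every quasi-smooth member mostly concern small index. Examples are the estimates of Boyer, Galicki and Koll\'ar \cite{BGK}, and the recent work on index one in \cite{CFST} and \cite{Mor}. The paper \cite{CFST} also constructs K-unstable quasi-smooth hypersurfaces of low index. Our main result allows any weights, dimension and codimension.

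\begin{maintheorem}\label{A}
Let $X$ be quasi-smooth with $\eta_{\min}>0$, and suppose that every $f_j$ vanishes to order at least $\mu$ at the origin. Then $X$ is K-stable if one of the following holds:
\begin{itemize}
\item[(i)] $(\mu-1)\,\eta_{\min}\geq 60c\,\eta_{\max}$;
\item[(ii)] $(\mu-1)\,\eta_{\min}^2\geq c$ and $\mu\geq 2c+3$.
\end{itemize}
\end{maintheorem}

One may always take $\mu=\lceil d_{\min}/a_{\max}\rceil$, which gives conditions on the weights and degrees alone. The ratio $\eta_{\max}/\eta_{\min}$ in (i) cannot be avoided. For every $\mu\geq3$ there are K-unstable quasi-smooth hypersurfaces of order $\mu$ with $\mu-1<\eta_{\max}/\eta_{\min}<\mu$; see Example \ref{sharp}. So for $c=1$ the constant $60$ cannot be replaced by any number less than $1$.

Quasi-smoothness is used only along the center of a minimizing divisor. We therefore prove the following stronger statement.

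\begin{maintheorem}\label{B}
Suppose that $\Spec R$ is klt, that $\eta_{\min}>0$, and that (i) or (ii) holds. If $X$ is not K-stable, then the center of every divisor computing $\delta(X,\Delta)$ meets the locus where $X$ is not quasi-smooth.
\end{maintheorem}

When all weights are one, (i) says that all degrees exceed $60c$, with no condition on the dimension or the index. We do not settle the conjecture for small degrees, and our theorem does not contain the result of \cite{Hu}. We do not know whether the factor $c$ in (i) is necessary.

The proof starts from the optimal degeneration of \cite{BLZ,LXZ}. We extend it to a degeneration $Y$ of the ambient affine space, giving the equations the smallest weight for which the extension is flat. The Abban--Zhuang method then gives an inequality between log discrepancies and expected vanishing orders on $Y$. The partial derivatives degenerate to commuting locally nilpotent derivations on $Y$, and the inequality forces typical functions to have large degree with respect to them. On the other hand, a vanishing theorem produces a valuation of small log discrepancy along which all derivatives of the $f_j$ vanish to high order. The derivations must then vanish to high order along this valuation as well, and this forces the degree to be small. Section \ref{estimates} contains the estimates on derivations, and Section \ref{proof} carries out the argument.

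By \cite{LXZ}, a K-stable Fano orbifold is K\"ahler--Einstein, and its link is then Sasaki--Einstein \cite{BGK}. Since $\eta_{\max}<1$, we obtain the following.

\begin{maincorollary}
The link of an isolated weighted homogeneous complete intersection singularity, whose equations have order at least $\mu\geq2$, admits a Sasaki--Einstein metric if
\[
0<I\leq\Big(1-\frac{60c}{\mu-1}\Big)(n+1)a_{\min}.
\]
\end{maincorollary}

\section{Preliminaries}

We work over $\C$. A graded algebra is a finitely generated domain $S$ with $S_0=\C$, graded by a positive real multiple of $\mathbb N$. We write $x_+=\max(x,0)$ and $x_-=(-x)_+$.

\subsection{Basic Notions}

All valuations on function fields below are real Abhyankar valuations, that is, quasi-monomial on some model. They may take negative values on $S$. This class is preserved by restriction to subfields. A valuation is \emph{homogeneous} if its value is the minimum of its values on homogeneous components.

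Let $u$ be a valuation on a function field of dimension $N$. Choose $z_1,\dots,z_N$ whose initial forms are algebraically independent. The order under $u$ of a form or polyvector field is the minimum order of its coefficients in the basis built from the $d\log z_i$. This is independent of the choice; see \cite{Tem}. For a derivation $\partial$ one has
\[
u(\partial)=\inf_g\big(u(\partial g)-u(g)\big).
\]
If $S$ is normal and Gorenstein, with homogeneous canonical generator $\Omega$, we put $A(u)=u(\Omega)$. This is the usual log discrepancy when $u\geq0$ on $S$.

Suppose that $\Spec R$ is klt. A divisor $E$ over $X$ defines a homogeneous valuation $v\geq0$ on $R$, by taking orders of vanishing of sections. It has rational values, and $A(v)=A_{X,\Delta}(E)$.

\begin{theorem}[{\cite[Theorem 1.2]{LXZ}, \cite{BLZ}}]\label{optimal}
If $(X,\Delta)$ is not K-stable, then $\delta=\delta(X,\Delta)\leq1$ and some divisor computes $\delta$. Every such divisor induces a special test configuration whose central fiber satisfies $\delta(X_0,\Delta_0)=\delta$.
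\end{theorem}

In terms of cones, $\bar R=\gr_vR$ is finitely generated, and $\Spec\bar R$ is the klt cone over $(X_0,\Delta_0)$. It is a principal prime divisor in the spectrum of the extended Rees algebra, and the canonical class is trivial on its complement. Hence $\bar R$ is Gorenstein. Its canonical generator has degree $I$ and $v$-weight $A(v)$.

\subsection{Filtrations}

Let $S$ be a graded algebra of dimension $N$, and let $u$ be a homogeneous valuation. Choose a homogeneous basis of $S$ compatible with the filtration defined by $u$, and set
\[
Z_\tau(u,\lambda)=\sum_g\exp\big(-\tau(\deg g+\lambda u(g))\big),
\]
where $g$ runs over the basis. Give $g$ the probability $\exp(-\tau\deg g)/Z_\tau(u,0)$. As $\tau\to0$, the variable $\tau u(g)$ converges in law, together with its moments. We denote the limit again by $u$, and its mean by $\E[u]$. Thus $\E[u]$ is $N$ times the limit of the average of $u/m$ over a compatible basis of $S_m$.

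The limit has a convex-geometric description \cite{LM,BC}. Take any Okounkov cone $\Sigma\subset\mathbb R^N$ of $S$, with the probability measure proportional to $\exp(-\deg)$ times Lebesgue measure. Then the law of $u$ is the law of its concave transform on $\Sigma$.

An arbitrary homogeneous basis gives a stochastically smaller variable than a compatible one. Any two filtrations have a common compatible basis \cite{AZ1}. In particular, $u\geq u_1+u_2$ implies $\E[u]\geq\E[u_1]+\E[u_2]$.

We also use the following result of Xu and Zhuang. It is the case $\alpha=g_*\pi^*L^{m-1}$ of \cite[Theorem 1.4]{XZ}.

\begin{theorem}\label{HN}
Let $M$ be a normal projective variety of dimension $m$, with an ample line bundle $L$. Let $M\dashrightarrow B$ be a dominant map with connected fibers to a smooth projective variety of dimension $d>0$, resolved by $\pi\colon M'\to M$ and $g\colon M'\to B$. Filter $H^0(M,rL)$ by the Harder--Narasimhan slopes of $g_*\pi^*(rL)$ with respect to $\alpha=g_*\pi^*L^{m-1}$. Then the limit of the average jumping number divided by $r$ is at least $\frac dm L^m$.
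\end{theorem}

\section{Estimates for Derivations}\label{estimates}

In this section $S$ is a normal Gorenstein graded algebra. A homogeneous derivation of negative degree is locally nilpotent. It preserves $\Omega$, because its divergence is a function of negative degree.

Fix finitely many commuting derivations $\partial_i$ of this kind, and let $Q\subset\operatorname{Der}(S)$ be the module they generate. Let $F\subset Q$ be a graded submodule of rank $j$ that is stable under every $[\partial_i,\cdot]$. Then $F\otimes\Frac S$ has a basis consisting of combinations of the $\partial_i$ whose coefficients are killed by all the $\partial_i$. If $\mathbb K$ is the field of invariants of $F$, it follows that $S\subset\mathbb K[y_1,\dots,y_j]$, where this basis acts as the $\partial/\partial y_l$. We write $\deg_F$ for the total degree in $y$, and $\deg_\partial$ when $F=S\partial$. The form $\Omega$ is the product of $dy_1\wedge\dots\wedge dy_j$ with a top form of $\mathbb K$. Hence the valuation $-\deg_F$ satisfies
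\begin{equation}\label{Adeg}
A(-\deg_F)=-j.
\end{equation}

\subsection{Spreading a Valuation Along a Derivation}

Let $\partial\neq0$ have degree $-w<0$. Let $u$ be a homogeneous valuation, and put $q=u(\partial)$. For $s\geq q$, the \emph{spread of $u$ along $\partial$ to level $s$} is
\[
u_s(g)=\min_{i\geq0}\big(u(\partial^ig)-si\big).
\]
It is the pullback of a Gauss valuation under $g\mapsto\exp(T\partial)g$, so it is a homogeneous valuation. It agrees with $u$ on $\ker\partial$, and $u_q=u$. Moreover $u_s(\partial)\geq s$, and $u_s(\partial')\geq u(\partial')$ whenever $\partial'$ commutes with $\partial$.

\begin{lemma}\label{spread}
We have $A(u_s)\leq A(u)-(s-q)$ and $u_s\geq u-(s-q)\deg_\partial$. If $\lambda\geq0$ and $\lambda s<w$, then
\[
Z_\tau(u_s,\lambda)\leq\frac{w-\lambda q}{w-\lambda s}\,Z_\tau(u,\lambda).
\]
\end{lemma}

\begin{proof}
The contraction $\iota_\partial\Omega$ is a top form of the field $\Frac(\ker\partial)$, on which $u$ and $u_s$ agree. Computing its order gives $A(u_s)+u_s(\partial)=A(u)+q$, which proves the first inequality. The second follows from the definition.

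For the third, it suffices to treat the partial sums $Z(s)$ over elements of bounded degree. These are continuous in $s$. Let $j(g)$ be the largest $i$ attaining the minimum in $u_s(g)$. If $j(g)\geq1$, then
\[
u_s(\partial g)=u_s(g)+s,\qquad j(\partial g)=j(g)-1 .
\]
Filter $S$ lexicographically by $(u_s,-j)$. For $j\geq1$, the derivation $\partial$ maps the graded piece with $(\deg,u_s,j)=(m,a,j)$ injectively to the piece $(m-w,a+s,j-1)$. So the part of $Z(s)$ with a given $j$ is at most $\exp(-\tau(w-\lambda s))$ times the part with $j-1$. The weighted average of $j$ is therefore at most $1/(\tau(w-\lambda s))$.

On a basis compatible with this filtration, $u_{s+\epsilon}=u_s-\epsilon j$ for small $\epsilon>0$. Hence the upper right derivative of $\log Z(s)$ is at most $\lambda/(w-\lambda s)$. Integrate from $q$ to $s$.
\end{proof}

\subsection{A Convex Geometric Estimate}

The next lemma shows that derivations vanishing to high order along a valuation give a small degree function, provided that the law of the valuation is concentrated.

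\begin{lemma}\label{ray}
Let $\partial_1,\dots,\partial_b$ be commuting, linearly independent over $S$, and of degrees $-w_i\leq-W<0$. Assume that they kill some element of positive degree, and let $Q$ be the module they generate. Then $\E[\deg_Q]\leq b/W$.

Suppose moreover that $u(\partial_i)\geq s>0$ for all $i$. For any $a\in\mathbb R$, put $D=\E|u-a|/s$. Then
\begin{equation}\label{rayineq}
\E[\deg_Q]\leq\frac{(4b+1.6\sqrt b+1)\,D}{1+4WD}.
\end{equation}
If $b=1$ and $u\geq0$ on $S$, then also $\E[\deg_Q]<\E[u]/s$.
\end{lemma}

\begin{proof}
Let $K=\bigcap\ker\partial_i$. For homogeneous $g\neq0$, let $J\in\mathbb N^b$ be the largest multi-index, in the degree-lexicographic order, with $\partial^Jg\neq0$. Then $\partial^Jg\in K$ and $\deg_Qg=|J|$. Record $J$, the degree of $\partial^Jg$, and its value under a flag valuation of $K$. This defines an Okounkov cone $\Sigma\subset\mathbb R_{\geq0}^b\times\mathbb R^{N-b}$.

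If $J_i\geq1$, applying $\partial_i$ lowers $J_i$ by one and leaves the other coordinates unchanged. So $\Sigma$ is stable under decreasing the coordinates $J_i$ towards zero. When $J_i$ decreases by $\epsilon$, the concave transform $G$ of $u$ increases by at least $s\epsilon$.

Condition on the last $N-b$ coordinates and on the direction $J/|J|$. Then $j=|J|$ has density $p(j)$ proportional to $j^{b-1}\exp(-wj)$ on an interval $[0,L]$, where $w\geq W$ and $L\leq\infty$. Its mean $m$ is at most $b/W$, which proves the first claim.

The variable $wj$ is stochastically smaller than a Gamma variable $\Gamma_b$ of shape $b$ and rate one. Stirling's bound gives $\E(\Gamma_b-b)_+\leq\sqrt{b/2\pi}\leq0.4\sqrt b$. Since $(jp)'=(b-wj)p$, we get
\[
jp(j)\leq\E(b-wj)_+\leq M:=b-Wm+0.4\sqrt b .
\]
So the quantile function $j(x)$, for $0<x<1$, satisfies $j'(x)\geq j(x)/M$. Put $D_0=\E|j-j(1/2)|$ and $\phi(x)=\min(x,1-x)$. We have $\int\phi=1/4$ and $|\phi-1/4|\leq1/4$. Therefore
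\[
MD_0=M\int_0^1\phi\,j'\,dx\geq\int_0^1\phi\,j\,dx\geq\frac{m-D_0}4 .
\]
Solving for $m$ gives \eqref{rayineq} with $m,D_0$ in place of $\E[\deg_Q],D$.

Along the ray, $G$ decreases at rate at least $s$. A median minimizes the mean absolute deviation, so the conditional mean of $|G-a|$ is at least $sD_0$. The right side of \eqref{rayineq} is increasing and concave in $D$. Averaging over the rays proves \eqref{rayineq}.

Finally, let $b=1$ and $G\geq0$. Then $L$ is finite and $G\geq s(L-j)$. Since $p$ is strictly decreasing, $m<L-m$. This gives the last claim.
\end{proof}

\subsection{An Estimate by Slopes}

For a torsion-free graded module $F$ of rank $j$, take a nonzero homogeneous $\sigma\in(\bigwedge^jF)^{**}$ and define
\[
\slope(F)=\frac1j\Big(-\deg\sigma+\frac{\operatorname{mult}(\operatorname{div}\sigma)}{\operatorname{mult}(S)}\Big).
\]
Here mult is the leading coefficient of the Hilbert series in $\exp(-\tau)$ as $\tau\to0$. This is the usual slope on $\Proj S$, normalized so that $S(a)$ has slope $a$.

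Suppose that a derivation of negative degree acts on $F$, compatibly with the Leibniz rule. Then it preserves the maximal destabilizing submodule $F_1$. Indeed, the induced map $F_1\to F/F_1$ is $S$-linear of negative degree, so it vanishes by comparison of slopes.

\begin{lemma}\label{slope}
Let $F\subset Q$ be stable under the $[\partial_i,\cdot]$, and semistable of rank $j$ and positive slope. Then $\E[\deg_F]\leq j/\slope(F)$.
\end{lemma}

\begin{proof}
The statement is invariant under rescaling the grading, so we use integer degrees. Adjoin at least two variables of degree one, killed by the $\partial_i$. This changes neither the law of $\deg_F$ nor the slope. It preserves semistability, because the maximal destabilizing submodule is stable under differentiation in the new variables.

Let $M$ be the Proj of the new algebra, $m=\dim M$, and $L=\mathcal O(a)$ an ample line bundle. The $F$-invariant rational functions on $M$ define a map $M\dashrightarrow B$ with connected fibers and $\dim B=m-j$. Choose $B$ smooth and such that no divisor of $M$ maps to a subset of codimension at least two. We use the notation of Theorem \ref{HN}.

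Let $\mathcal E\subset g_*\pi^*(rL)$ be a term of the Harder--Narasimhan filtration with minimal slope $\lambda$. Let $i$ be the largest value of $\deg_F$ on its generic fiber. Let $\mathcal E'$ be its quotient by the sections with $\deg_F<i$; this is torsion-free of slope at least $\lambda$. Taking the part of degree $i$ in $y$ gives a generically injective map
\[
g^*\mathcal E'\longrightarrow\operatorname{Sym}^iF^*\otimes\mathcal O(ar).
\]
This map is regular in codimension one on $M$. Indeed, it is the restriction to $F$ of the symmetric form with entries $\partial_{l_1}\cdots\partial_{l_i}h$, and local sections of $F$ are combinations of the $\partial_l$ with regular coefficients.

Symmetric powers of semistable sheaves are semistable, so $\lambda\leq(r-i\slope(F)/a)L^m$. Every global section $h$ of $\mathcal E$ therefore satisfies
\[
\slope(F)\,\frac{\deg_Fh}{ar}\leq1-\frac{\lambda}{rL^m}.
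\]
Average over a basis compatible with the Harder--Narasimhan filtration. Theorem \ref{HN} gives $\slope(F)\,\E[\deg_F]\leq(m+1)j/m$. Now let the number of adjoined variables tend to infinity.
\end{proof}

\section{Proof of Theorems A and B}\label{proof}

Theorem \ref{A} follows from Theorems \ref{B} and \ref{optimal}, since a quasi-smooth cone with $I>0$ is klt. To prove Theorem \ref{B}, suppose that $\delta\leq1$ is computed by a divisor whose center lies in the quasi-smooth locus. Let $v$ be the corresponding valuation of $R$.

Multiply all degrees by $(n+1)/(\delta I)$. Denote the new degrees of $x_i$ and $f_j$ by $w_i$ and $D_j$. With this grading $\E[v]=A(v)$, and the canonical generator of $R$ has degree $(n+1)/\delta$. Put
\[
W=\min w_i>1,\qquad W'=\max w_i,\qquad\eta=1-\frac1W,\qquad\eta'=1-\frac1{W'},\qquad\rho=\frac{\eta'}{\eta},\qquad\ell=\mu-1 .
\]
As $\delta\leq1$, we have $\eta\geq\eta_{\min}$ and $\rho\leq\eta_{\max}/\eta_{\min}$. So (i) gives $\ell\geq60c\rho$, and (ii) gives $\ell\eta^2\geq c$ and $\ell\geq2c+2$. In both cases
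\begin{equation}\label{basic}
\ell\eta>\eta'.
\end{equation}

\subsection{Degenerating the Ambient Space}

View $v$ as a function on $P$, with value $\infty$ on the ideal $(f_1,\dots,f_c)$. For $t>0$, define a homogeneous valuation on $P$ by
\[
v_t(g)=\min_J\big(v(\partial^Jg/\partial x^J)+t|J|\big).
\]
Some $c\times c$ Jacobian minor is a unit for $v$, so $v_t(f_j)=t$. Since $v_t\leq v$, there is a homomorphism $\gr_{v_t}P\to\bar R=\gr_vR$.

\begin{lemma}\label{ambient}
There is a smallest $t>0$ for which this homomorphism is surjective. For this $t$, put $S=\gr_{v_t}P$, graded by degree and by the weight $\wt$ given by $v_t$.
\begin{itemize}
\item[1.] $S$ is free over $\C[f_1,\dots,f_c]$, and $S/(f_1,\dots,f_c)=\bar R$. The variety $Y=\Spec S$ is Gorenstein and klt.
\item[2.] The $\partial/\partial x_i$ induce commuting derivations $\partial_i$ of degree $-w_i$ and weight $-t$. Their common kernel does not surject onto $\bar R$.
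\end{itemize}
\end{lemma}

\begin{proof}
Fix finitely many bihomogeneous generators of $\bar R$. Surjectivity means that each has a homogeneous lift $G\in P$ with $v_t(G)=v(G)$. This holds for large $t$. It fails for small $t$, because $v$ is nontrivial and $v_t\to0$ uniformly in each degree. As $G$ varies in a fixed degree, only finitely many functions $t\mapsto v_t(G)$ occur, and they are continuous and piecewise linear with rational coefficients. So a smallest $t$ exists, and it is rational.

Lift a bihomogeneous basis of $\bar R$ to elements $G_\alpha$ with $v_t(G_\alpha)=v(G_\alpha)$. The products $f^JG_\alpha$ form a basis of $P$. We claim that their initial forms are linearly independent. Consider a nontrivial combination $g=\sum f^Jh_J$ of products that all have value $a$, where each $h_J$ is a combination of the $G_\alpha$. Let $i$ be the smallest $|J|$ that occurs, so $v(h_J)=a-ti$ for some $J$ with $|J|=i$. Take the derivatives of $g$ of order $i$ in the $c$ variables of a unit Jacobian minor. Modulo $(f)$, they are obtained from the $h_J$ with $|J|=i$ by a matrix that is invertible over the valuation ring of $v$. One of them therefore has value $a-ti$, and so $v_t(g)=a$.

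This proves the claim, and with it the freeness and the description of the quotient. As $\bar R$ is Gorenstein and klt, inversion of adjunction and the grading show that $S$ and all $S/(f_1,\dots,f_j)$ are too.

The derivations $\partial_i$ exist because $v_t(\partial g/\partial x_i)\geq v_t(g)-t$. Suppose their common kernel surjects onto $\bar R$. Then the generators have lifts $G$ with $v(\partial^JG/\partial x^J)+t|J|>v(G)$ for all $J\neq0$. These lifts also work for a slightly smaller $t$, a contradiction.
\end{proof}

Let $S^0\subset S$ be the subring of weight zero. It is the coordinate ring of the cone over the center of $v$, and is generated by the $x_i$ with $v(x_i)=0$. All the $\partial_i$ kill $S^0$. Let $\fa\subset S$ be the ideal generated by the elements of $S^0$ of positive degree. The element $\partial_if_j$ is the restriction of $\partial f_j/\partial x_i$ to the center. Our assumptions on the order of the $f_j$ and on quasi-smoothness therefore give
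\begin{equation}\label{polars}
\partial_if_j\in S^0\cap\fa^{\ell},\qquad\operatorname{rank}(\partial_if_j)=c\ \text{ at every point of }Y^\circ=Y\setminus V(\fa).
\end{equation}

\begin{proposition}\label{futaki}
Let $u$ be a bihomogeneous valuation of $\Frac S$ with $u\geq0$ on $S^0$. Then
\[
\E[u]\leq A(u)-\sum_{j=1}^c\Big(1-\frac1{D_j}\Big)u(f_j).
\]
\end{proposition}

\begin{proof}
Adding $\wt$ to $u$ increases both sides by $A(v)+\sum t/D_j$. Adding $\deg$ increases the left side by $N$ and the right side by $(n+1)/\delta+c\geq N$. So we may replace $u$ by $u+s\wt-s'\deg$, where $s'\geq0$ is the minimum of $u(g)/\deg g$ on homogeneous elements of $S^0$, and $s\gg0$. Then $u\geq0$ on $S$, and its center lies in $\Spec\bar R$ and is not the vertex.

We now argue as in \cite{AZ1}. Put $H_j=\{f_j=0\}\subset Y$. Choose a basis of $S_m$ compatible with both $u$ and the flag $H_1\supset H_1\cap H_2\supset\cdots\supset\Spec\bar R$. Let $\Gamma$ be the sum of its divisors, scaled to have degree $N$. Then $u(\Gamma)\to\E[u]$ as $m\to\infty$. Write successively
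\[
\Gamma=\alpha_1H_1+\Gamma_1,\qquad\Gamma_1|_{H_1}=\alpha_2H_2|_{H_1}+\Gamma_2,\qquad\dots
\]
By Lemma \ref{ambient}, $\alpha_j\to1/D_j$. The restriction of $\Gamma_c$ to $\Spec\bar R$ is a nonnegative combination of basis type divisors of graded pieces of $\bar R$. Its degree tends to $n+1$, and the contribution of pieces of bounded degree tends to zero.

Fix $\beta<1$. By Theorem \ref{optimal} and \cite{BJ}, the restriction of $\beta\Gamma_c$ is log canonical away from the vertex for $m\gg0$. (A piece whose degree is not sufficiently divisible is treated by multiplying its basis by a fixed element and completing it to a basis.) Applying inversion of adjunction $c$ times shows that
\[
\Big(Y,\ \sum(1-\beta\alpha_j)H_j+\beta\Gamma\Big)
\]
is log canonical at the center of $u$. Let $m\to\infty$ and then $\beta\to1$.
\end{proof}

We record a lower bound in the opposite direction. Let $h$ be the height of $\fa$, and suppose $u\geq0$ on $S$ and $u(\fa)\geq1$. As $S$ is Cohen--Macaulay, it is free over $\C[g_1,\dots,g_h]$ for suitable $g_i\in S^0$ of a common degree $L$. We have $u(g_i)\geq L/W'$. Using a basis of the form $g^Js_\alpha$, we obtain for $\lambda\geq0$
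\begin{equation}\label{gamma}
\E[u]\geq\frac h{W'},\qquad\limsup_{\tau\to0}\frac{Z_\tau(u,\lambda)}{Z_\tau(u,0)}\leq\Big(1+\frac\lambda{W'}\Big)^{-h}.
\end{equation}

\subsection{Derivations Tangent to the Equations}

Let $Q$ be the module generated by the $\partial_i$, and let $b$ be its rank. Let $Q'\subset Q$ consist of the derivations that kill every $f_j$. By \eqref{polars}, its rank is $k=b-c\geq0$.

\begin{lemma}\label{k}
We have $k\geq1$.
\end{lemma}

\begin{proof}
Suppose $k=0$. By \eqref{polars}, there are unique sections $\zeta_j$ of $Q$ on $Y^\circ$ with $\zeta_jf_l=\delta_{jl}$, and $\partial_i=\sum_j(\partial_if_j)\zeta_j$. The $\zeta_j$ are combinations of the $\partial_i$ with coefficients in $\Frac S^0$, so they commute. If all were regular on $Y$, they would be locally nilpotent, and $S$ would be the polynomial ring in the $f_j$ over their common kernel. This contradicts Lemma \ref{ambient}.

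So the set $\mathcal J$ of indices $j$ for which $\zeta_j$ is not regular is nonempty. The derivations
\[
\xi_i=\sum_{j\in\mathcal J}(\partial_if_j)\zeta_j=\partial_i-\sum_{j\notin\mathcal J}(\partial_if_j)\zeta_j
\]
are regular and bihomogeneous of degree $-w_i$, and they kill $S^0$. Choose $j_0\in\mathcal J$ with $D_{j_0}$ minimal. Let $G$ be a prime divisor along which $\zeta_{j_0}$ has a pole, and put $u=\ord_G$. Then $G$ is a component of $V(\fa)$. It is therefore preserved by both gradings and by the $\xi_i$.

Let $\nu$ be the minimum of $u(g)/\deg g$ on homogeneous elements of $S^0$. The valuation $u-\nu\deg$ has a center on $\Spec S^0$ other than the vertex, so some Jacobian minor is a unit for it. By Cramer's rule, $\zeta_{j_0}=\sum\psi_i\xi_i$ with $u(\psi_i)\geq\nu(w_i-D_{j_0})$. Hence some $\xi=\xi_i$ satisfies
\[
0\leq q:=u(\xi)<\nu(D_{j_0}-w_i)\leq p:=\min_ju(\xi f_j).
\]
The last inequality uses the choice of $j_0$. Both $p$ and $q$ are integers, and $p\geq\ell$ by \eqref{polars}.

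The spread of $u$ along $\xi$ to level $p$ is nonnegative on $S^0$ and on the $f_j$. Lemma \ref{spread} and Proposition \ref{futaki} give
\[
(p-q)\big(1-\E[\deg_\xi]\big)\leq1-\E[u].
\]
If $q\geq1$, this is impossible, since Lemma \ref{ray} gives $\E[\deg_\xi]<\min(1,\E[u])$. If $q=0$, we use $\E[\deg_\xi]\leq1/W$ and $\E[u]\geq1/W'$ to get $\ell\eta\leq\eta'$. This contradicts \eqref{basic}.
\end{proof}

\begin{lemma}\label{lct}
We have $\lct(Y;\fa)\leq k+1$.
\end{lemma}

\begin{proof}
Suppose not. We adapt the standard argument for the stability of kernel bundles, as in \cite{BS}. Let $\mathcal D=(\bigwedge^kQ')^{**}$. By \cite{BCHM}, there is a small $\mathbb Q$-factorialization $Y'\to Y$ on which the transform $\mathcal D'$ is relatively nef. Kawamata--Viehweg vanishing gives $H^i(Y',\mathcal D')=0$ for $i>0$. The sheaf $\mathcal D'$ is Cohen--Macaulay by \cite[Corollary 5.25]{KM}.

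The log canonical threshold of an ideal is at most its height. So the preimage of $V(\fa)$ in $Y'$ has codimension at least $k+2$. If $U$ denotes its complement, it follows that
\begin{equation}\label{vanishing}
H^i(U,\mathcal D')=0\qquad\text{for }1\leq i\leq k.
\end{equation}

Put $\mathcal V=\bigoplus S(w_i)$ and $\mathcal L=\bigoplus S(D_j)$. The Jacobian map $\mathcal V\to\mathcal L$ is surjective on $Y^\circ$, and its kernel $\mathcal K$ surjects there onto $Q'$. This gives a nonzero graded map $\sigma\colon\bigwedge^k\mathcal K\to\mathcal D$. On $U$ we have the exact sequence
\[
0\to\operatorname{Sym}^k\mathcal L^*\to\cdots\to\mathcal L^*\otimes{\textstyle\bigwedge^{k-1}}\mathcal V^*\to{\textstyle\bigwedge^k}\mathcal V^*\to{\textstyle\bigwedge^k}\mathcal K^*\to0,
\]
in which all terms but the last are trivial bundles. Tensor it with $\mathcal D'$. By \eqref{vanishing}, $\sigma$ extends to a map $\bigwedge^k\mathcal V\to\mathcal D$, which we may take to be graded. So $\mathcal D$ has a nonzero element of degree at most $-kW$, and $\slope(Q')\geq W$.

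The module $Q'$ is stable under the $[\partial_i,\cdot]$, because $\partial_if_j\in S^0$. Hence so is its maximal destabilizing submodule $F$, which is bigraded by uniqueness. Lemma \ref{slope} gives
\[
\E[\deg_F]\leq\operatorname{rank}F/W<\operatorname{rank}F .
\]
But $\deg_F$ vanishes on $S^0$ and on the $f_j$. So \eqref{Adeg} and Proposition \ref{futaki} give $\E[\deg_F]\geq\operatorname{rank}F$, a contradiction.
\end{proof}

\subsection{Conclusion}

Apply Proposition \ref{futaki} to $-\deg_Q$, which has value $-1$ on each $f_j$. Together with \eqref{Adeg} and Lemma \ref{ray}, this gives
\begin{equation}\label{big}
k<\E[\deg_Q]\leq b/W,\qquad\text{and hence}\qquad b\eta<c .
\end{equation}
Reorder the derivations so that $\partial_1,\dots,\partial_b$ are linearly independent.

The two gradings and the flows of the $\partial_i$ generate a connected algebraic group that preserves $\fa$. On an equivariant log resolution, choose a divisor computing $\lct(Y;\fa)$. Let $u$ be its valuation, scaled so that $u(\fa)=1$. It is bihomogeneous. By Lemma \ref{lct} and \eqref{polars},
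\[
A:=A(u)\leq\min(k+1,h),\qquad u(\partial_i)\geq0,\qquad u(\partial_if_j)\geq\ell .
\]

\begin{proof}[Proof of Theorem \ref{B} under (i)]
Spread $u$ to level $\ell$ along $\partial_1,\dots,\partial_b$ in turn, doing nothing when the order of $\partial_i$ is already at least $\ell$. Let $q_i\geq0$ be the order of $\partial_i$ just before the $i$-th step, and put $T=\sum(\ell-q_i)_+$. The resulting valuation $u'$ satisfies $u'(\partial_i)\geq\ell$ for $i\leq b$. It is nonnegative on $S^0$ and on the $f_j$. Lemma \ref{spread} and Proposition \ref{futaki} give
\begin{equation}\label{mean}
\E[u']\leq A-T,\qquad\E[u'_-]\leq T/W .
\end{equation}
For the second inequality, use at each step a basis compatible with the current valuation and with $\deg_{\partial_i}$.

Put $m_0=A/W'-T/W$. In the same way, \eqref{gamma} gives $\E[u']\geq m_0$. Hence $0\leq\E[u']-m_0\leq A\eta'-T\eta$. Since $A\leq b$, \eqref{big} now gives
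\begin{equation}\label{room}
T\leq\rho A,\qquad\E[u']-m_0\leq c\rho\leq\ell/60 .
\end{equation}

Let $D=\inf_a\E|u'-a|/\ell$. As $b\geq2$, we have $1.6\sqrt b+1\leq2.4\sqrt b$. So \eqref{rayineq} and \eqref{big} give
\begin{equation}\label{key}
k<4D\,(c+0.6\sqrt b).
\end{equation}
We show that $D$ is too small for this to hold.

\emph{Suppose $k\leq100c$.} Take $a=0$. By \eqref{mean} and \eqref{room},
\[
D\leq\frac{A+T}\ell\leq\frac{2\rho(k+1)}\ell\leq\frac{k+1}{30c}.
\]
Since $k\geq1$ by Lemma \ref{k}, inequality \eqref{key} implies
\[
1<\frac2{15}\Big(1+\frac1k\Big)\Big(1+0.6\sqrt{1+k/c}\Big).
\]
For $k\leq19$ the right side is at most $\frac4{15}(1+0.6\sqrt{20})<0.99$. For $20\leq k\leq100c$ it is at most $0.14\,(1+0.6\sqrt{101})<0.99$. This is a contradiction.

\emph{Suppose $k\geq100c$.} Let $0<\lambda\leq1/(2\ell)$. Lemma \ref{spread}, \eqref{gamma} and Fatou's lemma give
\[
\log\E[\exp(-\lambda u')]\leq-A\log\Big(1+\frac\lambda{W'}\Big)+\frac{\lambda T}{W-\lambda\ell}\leq-\lambda m_0+\lambda^2\Big(\frac A2+2\ell T\Big).
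\]
By \eqref{room} and $\ell\geq60c\rho$,
\[
\frac A2+2\ell T\leq2.01\,\ell\rho\,(k+1)\leq s:=0.034\,\frac{k\ell^2}c .
\]
As $s\geq2\ell^2$, we may take $\lambda=1/\sqrt{2s}$. The inequality $x_+\leq\exp(\lambda x-1)/\lambda$ then gives
\[
\E(m_0-u')_+\leq\sqrt{2s}\,\exp(-1/2)\leq0.159\,\ell\sqrt{k/c}.
\]
Taking $a=m_0$ and using \eqref{room}, we get $D\leq1/60+0.318\sqrt{k/c}\leq0.32\sqrt{k/c}$. Since $b\leq1.01k$, the right side of \eqref{key} is at most
\[
1.28\sqrt{kc}+0.78\,k/\sqrt c\leq0.91\,k .
\]
This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} under (ii)]
Put $q=\min_{i\leq b}u(\partial_i)$ and $E=\E[u]$. By \eqref{gamma} and Proposition \ref{futaki}, $0<E\leq k+1$. If $q<\ell$, spread $u$ to level $\ell$ along a single $\partial_i$ of order $q$. Lemma \ref{spread} and Proposition \ref{futaki} give
\[
(\ell-q)\eta\leq k+1-E,
\]
and this also holds trivially if $q\geq\ell$. Adding one derivation at a time shows that $\E[\deg_Q]\leq\sum_{i\leq b}\E[\deg_{\partial_i}]$. So \eqref{big} and the last claim of Lemma \ref{ray} give $kq<bE$. Therefore
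\[
\ell\eta<k+1+E\Big(\frac{b\eta}k-1\Big).
\]
If $b\eta\leq k$, then $\ell\eta<k+1\leq b<c/\eta$, contrary to $\ell\eta^2\geq c$. If $b\eta>k$, then $1\leq k<c$ by \eqref{big}. Using $E\leq k+1$, we get
\[
\ell<\frac{(k+1)b}k=k+c+1+\frac ck\leq2c+2,
\]
contrary to $\ell\geq2c+2$.
\end{proof}

We finish with the example showing that condition (i) has the right order; compare the unstable hypersurfaces in \cite{CFST}.

\begin{example}\label{sharp}
Let $\ell,a\geq2$ and $d=\ell a+1$. Consider
\[
X=\{x^\ell y+y^d+z_1^d+\dots+z_n^d=0\}\subset\mathbb P(a,1,\dots,1),
\]
where $x$ has weight $a$. It is quasi-smooth, its equation has order $\mu=\ell+1$, and $I=n-(\ell-1)a$. We take $n$ large enough that $I>0$. Then $\eta_{\min}>0$ and
\[
\frac{\eta_{\max}}{\eta_{\min}}=\frac{n(1-1/a)+\ell}{1+(\ell-1)a}.
\]
Let $v$ be the valuation with $v(x)=0$, $v(z_i)=1$ and $v(y)=d$, whose graded ring is $\C[x,y,z]/(x^\ell y+\sum z_i^d)$. Then $A(v)=n$, and the Hilbert series gives $S(-K_X;v)=I(n+d-1)/(n+1)$. The inequality $S(-K_X;v)>A(v)$ is equivalent to $n(a-1)>\ell(\ell-1)a^2$, and hence to
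\[
(\mu-1)\,\eta_{\min}<\eta_{\max}.
\]
So $X$ is K-unstable whenever this holds. For the smallest such $n$, the ratio $\eta_{\max}/\eta_{\min}$ lies between $\mu-1$ and $\mu$.
\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[AZ22]{AZ1} H. Abban and Z. Zhuang, K-stability of Fano varieties via admissible flags, \emph{Forum Math. Pi} 10 (2022).

\bibitem[AZ23]{AZ2} H. Abban and Z. Zhuang, Seshadri constants and K-stability of Fano manifolds, \emph{Duke Math. J.} 172 (2023).

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[BJ20]{BJ} H. Blum and M. Jonsson, Thresholds, valuations, and K-stability, \emph{Adv. Math.} 365 (2020).

\bibitem[BLZ22]{BLZ} H. Blum, Y. Liu and C. Zhou, Optimal destabilization of K-unstable Fano varieties via stability thresholds, \emph{Geom. Topol.} 26 (2022).

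\bibitem[BS92]{BS} G. Bohnhorst and H. Spindler, The stability of certain vector bundles on $\mathbb P^n$, in \emph{Complex Algebraic Varieties}, Lecture Notes in Math. 1507, Springer, 1992.

\bibitem[BC11]{BC} S. Boucksom and H. Chen, Okounkov bodies of filtered linear series, \emph{Compos. Math.} 147 (2011).

\bibitem[BGK05]{BGK} C. Boyer, K. Galicki and J. Koll\'ar, Einstein metrics on spheres, \emph{Ann. of Math.} 162 (2005).

\bibitem[CDG26]{CDG} L. Campo, K. DeVleming and T. Duarte Guerreiro, K-stability of complete intersections, arXiv:2608.09293.

\bibitem[CFST26]{CFST} L. Campo, K. Fujita, T. Sano and L. Tasin, K-stability of Fano weighted hypersurfaces via plt flags and convex geometry, arXiv:2601.02974.

\bibitem[Fuj19]{Fuj} K. Fujita, K-stability of Fano manifolds with not small alpha invariants, \emph{J. Inst. Math. Jussieu} 18 (2019).

\bibitem[GMSY07]{GMSY} J. Gauntlett, D. Martelli, J. Sparks and S.-T. Yau, Obstructions to the existence of Sasaki--Einstein metrics, \emph{Comm. Math. Phys.} 273 (2007).

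\bibitem[Hu26]{Hu} Y. Hu, K-stability of a class of smooth Fano complete intersections, arXiv:2610.03311.

\bibitem[KM98]{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem[LM09]{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, Convex bodies associated to linear series, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem[LX26]{LX} K. Liu and H. Xu, K\"ahler--Einstein metrics on quartic hypersurfaces, arXiv:2611.38927.

\bibitem[LST22]{LST} Y. Liu, T. Sano and L. Tasin, Infinitely many families of Sasaki--Einstein metrics on spheres, arXiv:2203.08468.

\bibitem[LXZ22]{LXZ} Y. Liu, C. Xu and Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, \emph{Ann. of Math.} 196 (2022).

\bibitem[Mor26]{Mor} Y. Morita, K-stability of Fano 3-fold weighted complete intersections of index 1, arXiv:2612.29089.

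\bibitem[Tem16]{Tem} M. Temkin, Metrization of differential pluriforms on Berkovich analytic spaces, in \emph{Nonarchimedean and Tropical Geometry}, Springer, 2016.

\bibitem[XZ26]{XZ} C. Xu and Z. Zhuang, Polystability of the tangent sheaf of K-semistable Fano varieties, arXiv:2612.20209.

\bibitem[Zhu20]{Zhu} Z. Zhuang, Birational superrigidity and K-stability of Fano complete intersections of index 1, \emph{Duke Math. J.} 169 (2020).

\end{thebibliography}

\end{document}
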